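\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[A priori estimates on almost K\"ahler 4-manifolds]
{On the failure of Yau's $C^0$ estimate on almost K\"ahler 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed almost complex 4-manifold with a family of cohomologous
compatible symplectic forms whose volume forms are uniformly equivalent, but
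whose almost K\"ahler potentials are unbounded in $L^1$. Thus Yau's $C^0$ estimate
does not extend to the symplectic Calabi-Yau equation. We also disprove, on a
4-manifold with $b^+=1$, Donaldson's general conjecture on a priori bounds for
constraint manifolds with negative chords. His conjecture for the Calabi-Yau
equation with smooth positive volume form is not decided here.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J)$ be a closed almost complex 4-manifold tamed by a symplectic form
$\Omega$. In \cite{D}, Donaldson proposed to extend Yau's theorem \cite{Y} by
looking for a $J$-compatible symplectic form $\omega\in[\Omega]$ with prescribed
volume form,
\begin{equation}\label{CY}
\omega^2=e^F\Omega^2 .
\end{equation}
He placed this equation in a larger class, in which a closed 2-form is required to
take values in a given {\it constraint manifold}, and he proved the openness part
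of the continuity method. Draghici, Li and Zhang \cite{DLZ} applied this openness
to the cohomology groups $H^\pm_J$. For closedness Donaldson made two conjectures
on a priori bounds, the first for \eqref{CY} and the second for general constraints
with negative chords. Two of the problems which motivated them, the
tame-compatible question and the deformation of hypersymplectic triples, are
settled in the recent preprints \cite{O1}, \cite{O2}. As far as we know, both
conjectures on the estimates have remained open.

Work on the first conjecture has followed the steps of Yau's proof. Weinkove
\cite{W} reduced all the estimates to a $C^0$ bound for an {\it almost K\"ahler
potential} $\varphi$, and obtained this bound when the Nijenhuis tensor is small.
Tosatti, Weinkove and Yau \cite{TWY} showed that a bound on
$I_a(\varphi)=\int_M e^{-a\varphi}\Omega^2$ for some $a>0$ is enough. A bound on
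$\|\varphi\|_{L^1}$ is enough as well \cite{TW2}, \cite{GP}; see also \cite{To} and
the survey \cite{TW1}. In the K\"ahler case these bounds ask very little of $F$.
The $C^0$ norm of $\varphi$ is controlled by $\sup F$ \cite{Y}, or by
$\|e^F\|_{L^p}$ for any $p>1$ \cite{Ko}, and for small $a$ the integral
$I_a(\varphi)$ is bounded on all K\"ahler forms in the class \cite{Ti}. Our main
result is that none of these statements survives without integrability.

\begin{theorem}\label{main}
There exist a closed almost K\"ahler 4-manifold $(M,J,\Omega)$, a compact set
$\cL\subset M$ of measure zero, constants $c,C>0$, and $J$-compatible symplectic
forms $\omega_\ep\in[\Omega]$, $0<\ep\le\ep_0$, such that:

(i) $C^{-1}\Omega^2\le\omega_\ep^2\le C\,\Omega^2$;

(ii) as $\ep\to0$, the forms $\omega_\ep$ converge smoothly on $M\setminus\cL$,
while $|\omega_\ep|\ge c/\ep$ on $\cL$;

(iii) the potentials $\varphi_\ep$, normalized by $\sup\varphi_\ep=0$, tend to
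$-\infty$ uniformly on compact subsets of $M\setminus\cL$.

\noindent In particular, $\|\varphi_\ep\|_{L^p}$ and $I_a(\varphi_\ep)$ tend to
infinity for all $p>0$ and $a>0$.
\end{theorem}

Section 2 recalls the definitions and the two conjectures, and section 3 contains
the proof of Theorem \ref{main}. The set $\cL$ is a lamination by pseudo-holomorphic
curves with Cantor transversal. It carries no compact leaf, so the cohomology class
does not prevent its leaves from shrinking. The main tool is a differential operator
which produces closed $J$-invariant forms from functions, and so takes the place of
$dd^c$ (Lemma \ref{operator}).

\vspace{0.2cm}

In section 4 we let the forms blow up along a Levi-flat hypersurface instead. There
the solutions are explicit, and they disprove the second conjecture.

\begin{theorem}\label{general}
There exist a closed 4-manifold $M$ with $b^+=1$, an almost complex structure $J$
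tamed by a symplectic form $\Omega$, and a smooth family $\cP_\ep$,
$0\le\ep\le\ep_0$, of unimodular constraint manifolds with negative chords, all
asymptotic to $J$, with the following properties. For $\ep>0$ there is a smooth
closed form $\omega_\ep\subset\cP_\ep$ in the class $[\Omega]$, and
$\sup|\omega_\ep|\ge c/\ep$. No smooth closed form in the class $[\Omega]$ lies in
$\cP_0$.
\end{theorem}

Donaldson \cite[section 5.5]{D} had shown that the estimates fail if negative chords
are weakened to negative tangents. The model used for Theorem \ref{general} also
shows that the $C^0$ and second order estimates for \eqref{CY} fail when $e^F$ is
bounded in $C^\infty$ but not bounded away from zero (Theorem \ref{degenerate}).

\vspace{0.2cm}

We do not settle the first conjecture, in which the bounds may depend on all the
derivatives of $F$. Theorems \ref{main} and \ref{degenerate} show that a proof of it
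would have to use both the regularity of $F$ and its lower bound already at the
level of the $C^0$ estimate. Neither is needed for that step in K\"ahler geometry.

\section{Definitions and preliminary results}

We write $\omega'$ and $\omega''$ for the $J$-invariant and $J$-anti-invariant parts
of a 2-form $\omega$, and we put $d^cf=-df\circ J$. The letters $c$ and $C$ denote
positive constants, independent of $\ep$, which may change from line to line.

\subsection{The two conjectures}
A {\it constraint manifold} is a submanifold $\cP\subset\Lambda^2M$ which fibres
over $M$ with 3-dimensional fibres. It has {\it negative tangents} if the wedge
product is negative definite on the tangent spaces of the fibres, and {\it negative
chords} if in addition $(\omega_1-\omega_2)^2<0$ for any two distinct points of a
fibre. It is {\it unimodular} if $\omega^2$ equals a fixed volume form on $\cP$. The
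basic example is the {\it Calabi-Yau constraint}, which consists of the positive
$J$-invariant forms with given square.

\begin{conj}[\cite{D}, Conjecture 1]\label{conj1}
If $\cP$ is a Calabi-Yau constraint and $\Omega$ tames $J$, then there are
$C^\infty$ a priori bounds for closed forms $\omega\subset\cP$ with
$[\omega]=[\Omega]$.
\end{conj}

In Conjecture 2 of \cite{D} the constraint is more general, and the taming condition
is imposed on its asymptotic directions. Since we are giving a counterexample, we
consider only the case where these directions come from an almost complex structure,
and we require the approach to infinity to be smooth.

\begin{definition}
We say that $\cP$ is {\it asymptotic to $J$} if its closure in the radial
compactification of $\Lambda^2M$ is a compact smooth manifold with boundary,
transverse to the spheres at infinity, whose boundary is that of the Calabi-Yau
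constraint of $J$. This boundary is the set of rays of non-zero semi-positive
$J$-invariant forms with square zero. A family of such constraints is {\it smooth}
if the closures form a smooth family.
\end{definition}

\begin{conj}[a case of \cite{D}, Conjecture 2]\label{conj2}
If $\cP$ is unimodular, has negative chords and is asymptotic to an almost complex
structure tamed by $\Omega$, then there are $C^\infty$ a priori bounds for closed
forms $\omega\subset\cP$ with $[\omega]=[\Omega]$.
\end{conj}

A constraint with negative chords has at most one solution in each class
\cite[Proposition 1]{D}. The content of both conjectures is therefore that the
bounds are uniform in compact smooth families of data. Theorem \ref{general} says
that Conjecture \ref{conj2} is false.

\subsection{The almost K\"ahler potential}
If $\omega$ is a $J$-compatible symplectic form, the Laplacian of the associated
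metric is $\Delta_\omega f=2\,dd^cf\wedge\omega/\omega^2$. When $[\omega]=[\Omega]$,
the {\it potential} of $\omega$ is defined \cite{TWY} by
\begin{equation}\label{potential}
\Delta_\omega\varphi=4-4\,\frac{\Omega\wedge\omega}{\omega^2},\qquad \sup_M\varphi=0 .
\end{equation}
In the K\"ahler case it is a constant multiple of the usual potential.

\begin{lemma}\label{barrier}
Let $U\subset M$ be open with non-empty boundary, and let $f$ be smooth near
$\overline U$, with $\Delta_\omega f\ge\Delta_\omega\varphi$ on $U$. Then
$\min_{\partial U}\varphi\le\max_{\partial U}f-f(x)$ for every $x\in U$.
\end{lemma}

\begin{proof}
The function $\varphi-f$ is superharmonic on $U$. Hence
$-f(x)\ge\varphi(x)-f(x)\ge\min_{\partial U}\varphi-\max_{\partial U}f$.
\end{proof}

\subsection{Symplectic caps}
Two of our examples are first built on manifolds with boundary. We close them up
with the following theorem, in which the boundary may be disconnected.

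\begin{theorem}[Eliashberg \cite{El}, Etnyre \cite{Et}]\label{caps}
Let $(W,\Omega)$ be a compact symplectic 4-manifold. Suppose that $\partial W$
carries a positive contact structure on whose planes $\Omega$ is positive. Then
$(W,\Omega)$ embeds symplectically in a closed symplectic 4-manifold $M$.
\end{theorem}

\begin{cor}\label{closing}
Suppose in addition that $\Omega$ and $\omega_\ep=\Omega+d\lambda_\ep$ are compatible
with $J$ on $W$, where the $\lambda_\ep$ are supported in the interior of $W$. Then
$J$ and the $\omega_\ep$ extend to $M$, and the extended forms are $J$-compatible,
cohomologous to $\Omega$, and equal to $\Omega$ outside $W$.
\end{cor}

\begin{proof}
Extend $\lambda_\ep$ by zero. The structures compatible with $\Omega$ are the
sections of a bundle with contractible fibres, so $J$ extends to such a structure
on $M$.
\end{proof}

\section{Blow-up along a lamination}

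\subsection{Closed $J$-invariant forms on a local model}\label{model}
Let $U$ be a Riemann surface with local coordinate $z$, area form $dA$, Hodge star
$*$ and Laplacian $\Delta$, and let $\phi\in C^\infty(U)$. On $U\times\R^2$, with
coordinates $x=(x_1,x_2)$ on the second factor, put
\[
\xi^1=e^{\phi/2}dx_1,\quad \xi^2=e^{-\phi/2}dx_2,\qquad
X=(X_1,X_2)=(e^{\phi/2}x_1,\;e^{-\phi/2}x_2).
\]
Let $J$ be the almost complex structure with $(1,0)$-forms $dz$ and $\xi^1+i\xi^2$.
The {\it leaves} $U\times\{x\}$ are $J$-holomorphic. We denote by $d_z$ the
differential along the leaves. The subscripts $1,2$ on $f,\chi,\psi$ denote
derivatives in $x_1,x_2$.

Any 2-form can be written as
\[
\omega=u\,dx_1\wedge dx_2+\beta^1\wedge dx_1+\beta^2\wedge dx_2+h\,dA ,
\]
where $\beta^1,\beta^2$ are 1-forms along the leaves. It is $J$-invariant if and only
if $\beta^1=-e^\phi*\beta^2$. In that case we put $\gamma=e^{\phi/2}\beta^2$ and call
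$(u,\gamma,h)$ the {\it components} of $\omega$. We have
\[
\omega^2=2(uh-|\gamma|^2)\,dA\wedge dx_1\wedge dx_2 ,
\]
and $\omega$ is positive exactly when $u>0$ and $uh>|\gamma|^2$. Set
\[
L=e^{-\phi}\partial_1^2+e^{\phi}\partial_2^2,\qquad
\dot L=-e^{-\phi}\partial_1^2+e^{\phi}\partial_2^2 .
\]
From $d^cf=*d_zf+e^{-\phi}f_1\,dx_2-e^\phi f_2\,dx_1$ one finds that $(dd^cf)'$ has
components
\begin{equation}\label{levi}
u=Lf,\qquad \gamma=d_z(e^{-\phi/2}f_1)-*d_z(e^{\phi/2}f_2),\qquad h=\Delta f .
\end{equation}
In general $dd^cf$ is not $J$-invariant. The following correction is.

\begin{lemma}\label{operator}
For a function $\chi$ put $\psi=L\chi$ and
\[
\cD\chi=d\lambda_\chi,\qquad
\lambda_\chi=d^c\psi+(\dot L\chi)*d\phi-2\chi_{12}\,d\phi .
\]
Then $\cD\chi$ is $J$-invariant, and $u=L^2\chi$. The component $\gamma$ is a linear
combination of the derivatives $\nabla_z^l\partial_x^3\chi$ with $l\le1$, and $h$ of
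the derivatives $\nabla_z^l\partial_x^2\chi$ with $l\le2$, with coefficients
depending only on $z$. On a leaf where $\chi_{11}$ and $\chi_{12}$ vanish,
\[
h=\cE\psi:=\operatorname{div}(\nabla\psi+\psi\nabla\phi).
\]
\end{lemma}

\begin{proof}
Differentiating $\lambda_\chi$ gives $u=L\psi$ and
\begin{align*}
\beta^1&=-e^\phi d_z\psi_2-e^\phi\psi_2\,d\phi-*d_z\psi_1-(\dot L\chi_1)*d\phi
+2\chi_{112}\,d\phi,\\
\beta^2&=e^{-\phi}d_z\psi_1-e^{-\phi}\psi_1\,d\phi-*d_z\psi_2-(\dot L\chi_2)*d\phi
+2\chi_{122}\,d\phi,\\
h\,dA&=d_z\big(*d_z\psi+(\dot L\chi)*d\phi-2\chi_{12}\,d\phi\big).
\end{align*}
Therefore
\[
\beta^1+e^\phi*\beta^2=\big(e^\phi(\dot L-L)\chi_2+2\chi_{112}\big)\,d\phi
+\big(2e^\phi\chi_{122}-(\dot L+L)\chi_1\big)*d\phi=0 .
\]
The other statements are read off from these formulas. For the last one, note that
$\dot L\chi=\psi$ where $\chi_{11}=0$.
\end{proof}

We use $\cD$ to construct $J$-invariant Thom forms for the leaves. Let
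$G(X)=\frac1{8\pi}|X|^2\log|X|$ be the fundamental solution of the bi-Laplacian
$L^2$ in the $X$-plane. Fix a smooth radial non-increasing function $k_0\ge0$ of
integral one, supported in the unit disc. For a small $b>0$, to be chosen in Lemma
\ref{vertical}, put
\begin{equation}\label{kernel}
k=(1+a)\,b^{-2}k_0(\,\cdot\,/b)-a\,k_0,\qquad a=\frac{b^2}{1-b^2}.
\end{equation}
Then $\int k=1$ and $\int|X|^2k=0$. The circular means of a biharmonic function are
affine in the square of the radius. Hence the convolution $\Gamma$ of $k$ and $G$ is
a smooth function equal to $G$ for $|X|\ge1$.

\begin{lemma}\label{thom}
Let $y\in\R^2$, let $r$ be a smooth positive function on $U$, and write
$Z=X(z,x-y)$. Put
\[
G_{y,r}=r^2\,\Gamma(Z/r)+\tfrac1{8\pi}|Z|^2\log r,\qquad \Theta_{y,r}=\cD G_{y,r}.
\]
Then $G_{y,r}=G(Z)$ for $|Z|\ge r$. The form $\Theta_{y,r}$ is smooth, closed,
$J$-invariant and supported in $\{|Z|\le r\}$. Its components satisfy
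\[
u=r^{-2}k(Z/r),\qquad |\gamma|\le C/r,\qquad |h|\le C,
\]
where $C$ depends only on $k$, on $\|\phi\|_{C^2}$ and on $\|d\log r\|_{C^1}$.
\end{lemma}

\begin{proof}
We may take $y=0$. The first assertion is immediate. For $\chi=|X|^2\log|X|$ we have
$\psi=4\log|X|+4$ and
\[
d_z\psi=2\,\frac{X_1^2-X_2^2}{|X|^2}\,d\phi=-(\dot L\chi)\,d\phi,\qquad
\chi_{12}=\frac{2X_1X_2}{|X|^2}.
\]
It follows that
\[
\lambda_\chi=\frac{4\,(X_1\xi^2-X_2\xi^1-X_1X_2\,d\phi)}{|X|^2}=4\,d\arg(X_1+iX_2).
\]
Thus $\cD G=0$ away from $X=0$, which gives the statement on the support. On
$\{|X|\le r\}$ the derivatives $\nabla_z^l\partial_x^j$ of $r^2\Gamma(X/r)$ are
$O(r^{2-j})$ for $l\le2$. Finally $\cD(|X|^2\log r)=4(\Delta\log r)\,dA$. The
estimates now follow from Lemma \ref{operator}.
\end{proof}

\subsection{The lamination}
The manifold we glue from this model is a thickening of a foliation of Hirsch's type
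\cite{Hi}, with an exceptional minimal set.

\subsubsection{Construction}
Consider the pair of pants and the harmonic function
\[
P=\{z\in\mathbb C : e^{-1}\le|z^2-1|\le e\},\qquad H=\tfrac14\big(3+\log|z^2-1|\big).
\]
We have $H=1$ on the outer boundary $\partial_0P$, and $H=1/2$ on the inner
boundaries $\partial_1P$, $\partial_2P$. The only critical point of $H$ is $z=0$.
For $j=1,2$, the equation $\iota_j(z)^2-1=e^{-3/2}\sqrt{z^2-1}$ defines a
biholomorphism $\iota_j$ from a neighborhood of $\partial_0P$ to a neighborhood of
$\partial_jP$, and $H\circ\iota_j=H/2$. Choose $dA$ so that the $\iota_j$ preserve it
near the boundary. We take
\[
\phi=6\log H,\qquad\mbox{so that}\quad X_1=H^3x_1,\quad X_2=H^{-3}x_2 .
\]

Let $\Lambda\subset[0,1]$ be the Cantor set generated by the maps
$t\mapsto(t+7j-7)/8$, $j=1,2$. We smooth the distance to $\Lambda$ as follows. Fix a
smooth function $d_0$ on $(0,1)$ which lies between $\frac12\min(t,1-t)$ and
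$\min(t,1-t)$, and equals the latter outside the middle third. On a gap $(t_0,t_1)$
of $\Lambda$ put $\bar d(t)=(t_1-t_0)\,d_0\big(\frac{t-t_0}{t_1-t_0}\big)$. Elsewhere
put $\bar d={\rm dist}(\cdot,\Lambda)$. Then $\bar d$ is Lipschitz, and
$|\bar d^{(j)}|\le C_j\bar d^{\,1-j}$ off $\Lambda$. Moreover
$\bar d((t+7j-7)/8)=\bar d(t)/8$ for $t\in[-2,3]$. Set
\[
D=H^3\,\bar d(x_1),\qquad F_j(x_1,x_2)=\big((x_1+7j-7)/8,\;8x_2\big).
\]

Let $N$ be obtained from the set $\{D<10^{-2},\,|X_2|<10^{-2}\}\subset P\times\R^2$
by the identifications
\[
(\iota_j(z),x)\sim(z,F_j(x)),\qquad j=1,2 .
\]
The part of this set over $\partial_0P$ splits into two pieces, according as $x_1$ is
near $[0,1/8]$ or near $[7/8,1]$. They are glued bijectively to the parts over
$\partial_1P$ and $\partial_2P$. So $N$ is an open 4-manifold. The identifications
preserve the leaves, the forms $\xi^1$, $\xi^2$, $d\phi$, $dA$, and the functions $D$
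and $X_2$. Hence $J$, $\cD$ and the components of a $J$-invariant form are globally
defined on $N$. The set
\[
\cL=\{D=X_2=0\}
\]
is a compact union of leaves, locally of the form $U\times\Lambda\times\{0\}$. All
estimates below are made in the chart $P\times\R^2$, where $\phi$ and its derivatives
are bounded.

\subsubsection{Distance functions}
Fix smooth even functions $\varsigma>0$ and $0\le\zeta\le1$ on $\R$. We require that
$\varsigma$ be constant near $0$, with $\varsigma(t)=|t|$ for $|t|\ge1$, and that
$\zeta=0$ on $[-1,1]$ and $\zeta=1$ outside $[-2,2]$. Put
\[
s=D\,\varsigma(X_2/D),\qquad s_\ep=\ep\,\varsigma(s/\ep),
\]
with $s=|X_2|$ where $D=0$. Then $s$ is comparable to $D+|X_2|$ and is smooth off
$\cL$. The function $s_\ep$ is smooth, is comparable to $s+\ep$, and equals $s$ where
$s\ge\ep$.

We say that $f$ has {\it order} $m$ if
$|\nabla_z^l\partial_x^jf|\le C_{jl}\,s^{m-j}$ on $N\setminus\cL$ for all $j,l$. The
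function $s$ has order 1, and $s_\ep$ satisfies the same estimates with $s_\ep$ in
place of $s$, uniformly in $\ep$.

\subsubsection{Some inequalities on $P$}
Let $q$ be a smooth function supported in the interior of $P$ and equal to $|z|^2$
near $0$, and put $g_\pm=\pm1+\delta q$. For small $\delta>0$ we have $g_+>0$, and
the five functions
\begin{equation}\label{five}
\begin{gathered}
\cE(g_-),\qquad \cE(g_-H^{-3}),\qquad \cE(g_+H^3),\\
\Delta(g_+H^6),\qquad g_+\Delta(g_+H^{-6})-2|d(g_+H^{-3})|^2
\end{gathered}
\end{equation}
are positive on $P$. Indeed, since $H$ is harmonic,
\[
\cE H^m=(m+6)(m-1)H^{m-2}|dH|^2,\qquad \Delta H^m=m(m-1)H^{m-2}|dH|^2 .
\]
For $\delta=0$ the five functions are therefore $|dH|^2$ times a power of $H$ times
$6$, $12$, $18$, $30$, $24$, respectively. They vanish only at $z=0$, and there their
derivatives in $\delta$ are positive multiples of $\Delta q>0$. We fix such a
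$\delta$.

\begin{lemma}\label{convex}
The lamination $\cL$ has arbitrarily small compact neighborhoods $W\subset N$ with
smooth boundary, such that the complex tangencies of $\partial W$ form a positive
contact structure, oriented by $J$.
\end{lemma}

\begin{proof}
Consider
\[
\varrho=g_+X_2^2+\theta\,g_+D^2\big(1-\zeta(X_2/D)\big),\qquad \theta>0 .
\]
It is comparable to $s^2$ and smooth off $\cL$. By \eqref{levi}, the components of
$(dd^c(g_+X_2^2))'$ satisfy $u=2g_+$, $|\gamma|\le C|X_2|$, $|h|\le CX_2^2$. The last
function in \eqref{five} gives $uh-|\gamma|^2\ge cX_2^2$. So this form is at least
$c\,(dx_1\wedge dx_2+X_2^2\,dA)$.

The function $f=g_+D^2(1-\zeta(X_2/D))$ has order 2 and is supported where
$|X_2|\le2D$. Hence the components of $(dd^cf)'$ satisfy $|u|\le C$ and
$|\gamma|\le CD$. By the fourth function in \eqref{five}, $h\ge cD^2$ where
$|X_2|\le D$, and so $h\ge cD^2-CX_2^2$ everywhere. It follows that, for small
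$\theta$, $(dd^c\varrho)'$ is at least the form with components
$(c,\theta\gamma,cX_2^2+c\theta D^2)$. This is positive off $\cL$ once $\theta$ is
small. Take $W=\{\varrho\le\varrho_0\}$ for a small regular value $\varrho_0$. The
contact form is $d^c\varrho$.
\end{proof}

We fix a small such $W$.

\begin{remark}{\rm
No leaf of $\cL$ is compact, since the exact form $-d*d\phi$ is positive on the
leaves away from $z=0$. A strictly pseudoconvex domain in a complex surface cannot
contain such a lamination, because its holomorphic functions separate points outside
finitely many compact curves \cite{Gr}. So integrability fails here in an essential
way.}
\end{remark}

\subsection{Construction of the forms}
The form $\omega_\ep$ will be a sum of two closed $J$-invariant forms. One is positive
along the leaves, and the other is positive in the transverse direction.

\begin{lemma}\label{horizontal}
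For small $\ep>0$ there are smooth functions $\chi_\ep$ on $W$ such that the
components of $\cD\chi_\ep$ satisfy
\[
|u|\le C/s_\ep,\qquad |\gamma|\le C,\qquad c\,s_\ep\le h\le C s_\ep .
\]
They converge smoothly on $W\setminus\cL$ as $\ep\to0$, and are independent of $\ep$
near $\partial W$.
\end{lemma}

\begin{proof}
For a small $\theta>0$ put $\chi_0=\chi'+\theta\chi''$, where
\[
\chi'=g_-|X_2|^3\,\zeta\Big(\frac{X_2}{\theta^2D}\Big),\qquad
\chi''=g_+X_2^2D\,\Big(1-\zeta\Big(\frac{X_2}{D}\Big)\Big).
\]
Both functions are smooth off $\cL$ and have order 3. We estimate the components
$h'$, $h''$ of $\cD\chi'$, $\cD\chi''$, with constants independent of $\theta$.

Where $|X_2|>2\theta^2D$, Lemma \ref{operator} and \eqref{five} give
$h'=6|x_2|\,\cE(g_-H^{-3})\ge c|X_2|$. Where $\theta^2D\le|X_2|\le2\theta^2D$, each
$x$-derivative of $\chi'$ costs at most a factor $C/|X_2|$ and each $z$-derivative a
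factor $C$, so $|h'|\le C|X_2|$. Elsewhere $h'=0$. Thus
\[
h'\ge c|X_2|-C\theta^2D .
\]
On $\{X_2=0\}$ the derivatives $\chi''_{11}$ and $\chi''_{12}$ vanish, so
$h''=2\bar d(x_1)\,\cE(g_+H^3)\ge cD$ there. Since $|\partial_2h''|\le C$, we get
\[
h''\ge cD-C|X_2| .
\]
Fixing $\theta$ small, we obtain $h\ge c\,s$ for $\cD\chi_0$.

Let $\zeta_1$ be a cutoff function supported in the interior of $W$ and equal to $1$
near $\cL$, and define
\[
\chi_\ep=\zeta(s/\ep)\,\chi_0+A\ep\,\zeta_1\,g_-X_2^2 .
\]
The first term has order 3, uniformly in $\ep$, and vanishes where $s\le\ep$. So it
satisfies the required upper bounds. It has $h\ge cs$ where $s\ge2\ep$, and
$h\ge-C\ep$ where $s\le2\ep$. For the second term, note that
$\cD(g_-X_2^2)=2\,\cE(g_-)\,dA\ge c\,dA$. For $A$ large, the estimates therefore hold
on the neighborhood of $\cL$ where $\zeta_1=1$. On the rest of $W$ the function $s$
is bounded below and the second term is $O(\ep)$ in $C^4$, so they hold there too
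when $\ep$ is small.
\end{proof}

For the transverse direction we start from the density
\[
u_0=(D\,|X_2|)^{-1/2}=\big(\bar d(x_1)\,|x_2|\big)^{-1/2}.
\]
It is globally defined on $N$ and constant along the leaves. Thus
$u_0\,dx_1\wedge dx_2$ is a closed positive current. It is at least $c/s$ times the
transverse area form, but it is singular on a set much larger than $\cL$. We will
smooth it at a scale proportional to $s_\ep$, in the spirit of Demailly's
regularization \cite{De}. For a point $(z,x)$ and $0<r<1$, write
\[
B_r=\{y:|X(z,x-y)|\le r\},\qquad w_r=\big((D+r)(|X_2|+r)\big)^{-1/2}.
\]

\begin{lemma}\label{weight}
We have $\inf_{B_{2r}}u_0\ge c\,w_r$ and $\int_{B_{2r}}u_0\,dy\le Cr^2w_r$.
\end{lemma}

\begin{proof}
The first inequality holds because $D$ and $X_2$ are Lipschitz in $x$. For the
second, it is enough to show that for $K=\Lambda$ or $K=\{0\}$, and
$I=[t_0-\ell,t_0+\ell]$,
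\[
\int_I{\rm dist}(t,K)^{-1/2}\,dt\le C\ell\,\big({\rm dist}(t_0,K)+\ell\big)^{-1/2}.
\]
This is clear if ${\rm dist}(t_0,K)\ge2\ell$. Otherwise, the points of $I$ within
distance $8^{-n}\ell$ of $K$ are covered by $C2^n$ intervals of length $8^{-n}\ell$.
The integral is then at most $C\ell^{1/2}\sum_n4^{-n}8^{n/2}\le C\ell^{1/2}$.
\end{proof}

\begin{lemma}\label{vertical}
For all small $\eta>0$ and $\ep>0$ there is a smooth closed $J$-invariant form
$T_\ep$ on $W$ whose components satisfy, with $r=\eta s_\ep$,
\[
c\,w_r\le u\le Cw_r,\qquad |\gamma|\le Cr\,w_r,\qquad |h|\le Cr^2w_r .
\]
The constants do not depend on $\eta$ or $\ep$. For fixed $\eta$ and $\ep'<\ep$, we
have $T_\ep-T_{\ep'}=\cD\chi$ for a smooth function $\chi$ supported in
$\{s\le C\ep\}$.
\end{lemma}

\begin{proof}
For each $y$ let $r_y(z)=\eta\,s_\ep(z,y)$, and define
\[
T_\ep=\int\Theta_{y,r_y}\,u_0(y)\,dy .
\]
Only the points $y$ with $|X(z,x-y)|\le r_y(z)$ contribute at $(z,x)$. The function
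$s_\ep$ is uniformly Lipschitz in $x$. So, for $\eta$ small, these points lie in
$B_{2r}$, and
\begin{equation}\label{slow}
r/2\le r_y(z)\le2r\qquad\mbox{for all } y\in B_{2r}.
\end{equation}
The definition is thus local, and all its ingredients are preserved by the
identifications in $N$. As $u_0$ is locally integrable and $r_y\ge c\eta\ep$, we may
differentiate under the integral. Hence $T_\ep$ is a smooth closed $J$-invariant form
on $W$.

The derivatives of $\log r_y$ in $z$ are bounded independently of $y$, $\eta$ and
$\ep$. The three upper bounds therefore follow from Lemmas \ref{thom} and
\ref{weight}. For the lower bound we use the two terms of \eqref{kernel}. Let
$k_b=b^{-2}k_0(\cdot/b)$, which is radially non-increasing. By \eqref{slow},
\[
r_y^{-2}k_b(Z/r_y)\ge(2r)^{-2}k_b(2Z/r),
\]
and the right side has integral $1/16$ in $y$. Lemma \ref{weight} now gives
\[
u\ge\tfrac1{16}\inf_{B_{2r}}u_0-4a\,r^{-2}(\sup k_0)\int_{B_{2r}}u_0\,dy
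\ge(c-Ca)\,w_r ,
\]
where $c$ and $C$ do not depend on $b$. We fix $b$ so small that $Ca\le c/2$.

Finally, let $r'_y=\eta s_{\ep'}(\cdot,y)$. Then $T_\ep-T_{\ep'}=\cD\chi$ with
\[
\chi=\int\big(G_{y,r_y}-G_{y,r'_y}\big)\,u_0(y)\,dy .
\]
The integrand is smooth in $(z,x)$. It vanishes if $s(z,y)\ge\ep$, and also if
$|Z|\ge\max(r_y,r_y')$. So $\chi$ is a globally defined smooth function with the
stated support.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
For a small $\tau>0$ take $\eta=\tau^2$ and put
\[
\omega_\ep=T_\ep+\tau\,\cD\chi_\ep .
\]
With $r=\eta s_\ep$ we have $c/s_\ep\le w_r\le1/r$. By Lemmas \ref{horizontal} and
\ref{vertical}, the components of $\omega_\ep$ satisfy, for $\tau$ small,
\begin{gather*}
u\ge c\,w_r-C\tau/s_\ep\ge\tfrac c2\,w_r,\qquad
h\ge c\tau s_\ep-Cr=(c\tau-C\tau^2)\,s_\ep,\\
|\gamma|^2/u\le C\big(r^2w_r+\tau^2/w_r\big)\le C\tau^2s_\ep .
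\end{gather*}
Fix $\tau$ so small that $|\gamma|^2\le\frac12uh$ and $h\ge\frac12c\tau s_\ep$.
Together with the upper bounds $u\le C/(\eta s_\ep)$ and $h\le Cs_\ep$, this gives
\begin{equation}\label{equiv}
c\Big(\frac{dx_1\wedge dx_2}{s_\ep}+s_\ep\,dA\Big)\le\omega_\ep\le
C\Big(\frac{dx_1\wedge dx_2}{s_\ep}+s_\ep\,dA\Big)\qquad\mbox{on } W .
\end{equation}

Fix a small $\ep_0$ and let $\Omega=\omega_{\ep_0}$. By the same two lemmas,
$\omega_\ep-\Omega$ is $\cD$ of a function supported in the interior of $W$. Lemma
\ref{convex} allows us to apply Corollary \ref{closing}. We obtain a closed manifold
$M$, and we keep one component of it which meets $\cL$. Now (i) and the lower bound
in (ii) follow from \eqref{equiv}. On a compact subset of $W\setminus\cL$ the form
$T_\ep$ is independent of $\ep$ for small $\ep$, and $\chi_\ep$ converges. Thus
$\omega_\ep$ converges smoothly on $M\setminus\cL$, and the limit is positive by
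\eqref{equiv}.

It remains to prove (iii). By \eqref{equiv} we have
$\Omega\wedge\omega_\ep\ge(c/s_\ep)\,\omega_\ep^2$ on $W$, so that
\[
\Delta_{\omega_\ep}\varphi_\ep\le4-c/s_\ep .
\]
By \eqref{levi}, the components of $(dd^c\log s_\ep)'$ are $O(s_\ep^{-2})$,
$O(s_\ep^{-1})$ and $O(1)$. Using \eqref{equiv} again,
\[
|\Delta_{\omega_\ep}\log s_\ep|\le C/s_\ep .
\]
Hence there are small constants $c_1,s_1>0$ such that $f=-c_1\log s_\ep$ satisfies
$\Delta_{\omega_\ep}f\ge\Delta_{\omega_\ep}\varphi_\ep$ on $U=\{s<s_1\}$, for all
$\ep\le s_1$. Lemma \ref{barrier}, applied at a point of $\cL$, yields
\begin{equation}\label{down}
\min_{\partial U}\varphi_\ep\le c_1\log\ep+C .
\end{equation}

The open set $M\setminus\cL$ is connected, because $\Lambda\times\{0\}$ does not
locally separate $\R^2$. On it the functions $-\varphi_\ep\ge0$ solve the equations
\eqref{potential}. The coefficients and right sides converge smoothly there, and the
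limit operator is elliptic. For a compact set $K\subset M\setminus\cL$ containing
$\partial U$, the Harnack inequality \cite[Theorems 8.17 and 8.18]{GT} gives
\[
\sup_K(-\varphi_\ep)\le C_K\big(\inf_K(-\varphi_\ep)+1\big).
\]
By \eqref{down} the left side tends to infinity, and (iii) follows.
\end{proof}

\section{Blow-up along a Levi-flat hypersurface}

\subsection{Invariant forms}
Let $Y$ be the mapping torus of a matrix in $SL(2,\mathbb Z)$ with trace greater
than $2$. It has a global coframe with
\[
de^0=0,\qquad de^1=e^0\wedge e^1,\qquad de^2=-e^0\wedge e^2 .
\]
On $Y\times\R$, with coordinate $\rho$ on the second factor, we consider the forms
\[
\omega_{p,r}=d(p\,e^1+r\,e^2),
\]
where $p,r$ are functions of $\rho$. Primes on functions of $\rho$ denote
derivatives. Forms of this kind were used by Geiges \cite{Ge} and Mitsumatsu
\cite{Mi} to construct symplectic manifolds with disconnected convex boundary.

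For a constant $\kappa$ put $e^3=d\rho+\kappa\rho\,e^0$. Let $J_\kappa$ be the almost
complex structure with $(1,0)$-forms $e^3+ie^1$ and $e^2+ie^0$. The hypersurface
$\{\rho=0\}$ is Levi-flat. Abbreviating $e^i\wedge e^j$ to $e^{ij}$, we set
\[
\alpha=e^{30}+e^{12},\qquad \nu=e^{30}-e^{12},\qquad \sigma=e^{31}+e^{20}.
\]
The form $\alpha=d\rho\wedge e^0+e^{12}$ is closed and anti-invariant. The forms
$\nu$ and $\sigma$ are invariant, $\sigma$ is positive, and
$\sigma^2=\alpha^2=-\nu^2$. We have
\[
\omega_{p,r}=p'\,e^{31}+(r+\kappa\rho r')\,e^{20}+r'\,e^{32}+(\kappa\rho p'-p)\,e^{10},
\]
and consequently
\begin{equation}\label{square}
\omega_{p,r}^2=(pr)'\,\alpha^2,\qquad
\omega_{p,r}\wedge e^{30}=\omega_{p,r}\wedge e^{12}=0 .
\end{equation}
The form $\omega_{p,r}$ is $J_\kappa$-invariant if and only if
\begin{equation}\label{ode}
r'=\kappa\rho p'-p ,
\end{equation}
and it is then positive if and only if $p'>0$ and $(pr)'>0$.

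In both examples below, $p=p_\ep(\rho)$ is the real solution of
\begin{equation}\label{cubic}
p^3+\ep p=\rho .
\end{equation}
It is smooth in $(\ep,\rho)$ for $\ep\ge0$, except at $(0,0)$. Note that
$p'=1/(3p^2+\ep)$, so $p'(0)=1/\ep$. In terms of the variable $p$, equation
\eqref{ode} reads
\begin{equation}\label{ode2}
dr/dp=(\kappa-3)p^3+(\kappa-1)\ep p .
\end{equation}

\subsection{Constraints with negative chords}
We work in one fibre of $\Lambda^2$, with the bilinear form
$\langle\omega_1,\omega_2\rangle=\omega_1\wedge\omega_2/\alpha^2$. We call
$t(\omega)=\langle\omega,\sigma\rangle$ the {\it trace} of $\omega$.

\begin{lemma}\label{chords}
Let $V$ be a smooth function on $(0,\infty)$ with
\begin{equation}\label{slope}
0<V<1,\qquad 0\le-t\,\frac{dV}{dt}\le\frac98\,V .
\end{equation}
Then
\[
P_V=\big\{\omega:\ \omega'>0,\quad \omega''=\big(1-\tfrac12V(t(\omega))\big)\alpha,
\quad \omega^2=\alpha^2\big\}
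\]
is diffeomorphic to $\R^3$ and has negative chords. If $V$ is a smooth function of
$1/t$ near $1/t=0$, then $P_V$ is asymptotic to $J_\kappa$.
\end{lemma}

\begin{proof}
Write $1-V/2=\tanh w$. Then $w>0$ and
\[
0\le t\,\frac{dw}{dt}=\frac{-2t\,dV/dt}{V(4-V)}\le\frac34 .
\]
Let $\mathbb H$ be the hyperboloid of positive invariant forms with
$\langle S,S\rangle=1$, with its hyperbolic metric. The points of $P_V$ are the forms
\[
\omega=\frac{S+(\sinh w(t))\,\alpha}{\cosh w(t)},\qquad S\in\mathbb H,\quad
t\cosh w(t)=\langle S,\sigma\rangle=\cosh{\rm dist}(S,\sigma).
\]
The function $\log(t\cosh w(t))$ has derivative at least $1$ with respect to
$\log t$. So the last equation determines $t$ as a smooth function of $S$, with
$|d\log t|\le1$. Hence $S$ parametrizes $P_V$, and $|dw|\le3/4$ on $\mathbb H$. The
induced form on $P_V$ is $(dw^2-|dS|^2)/\cosh^2w$, which is negative definite. For
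two distinct points we have ${\rm dist}(S_1,S_2)>|w_1-w_2|$, and so
\[
\langle\omega_1,\omega_2\rangle
=\frac{\cosh{\rm dist}(S_1,S_2)+\sinh w_1\sinh w_2}{\cosh w_1\cosh w_2}>1 .
\]
This says that $(\omega_1-\omega_2)^2<0$.

For the last assertion write $\omega'=t\sigma+\mu$ with
$\langle\mu,\sigma\rangle=0$. Near infinity, $1/t$, $\mu/t$ and $\omega''/t$ are
coordinates on the radial compactification. In these coordinates $P_V$ is given by
\[
\omega''/t=(1-V/2)\,\alpha/t,\qquad
-\langle\mu/t,\mu/t\rangle=1-(V-V^2/4)/t^2 .
\]
These equations are smooth and non-degenerate up to $1/t=0$, where they describe the
null semi-positive invariant rays.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

\begin{proof}
Let $M=Y\times\R/\mathbb Z$. Since $b_1(Y)=1$, we have $b_2(M)=2$ and $b^+(M)=1$.
Take $\kappa=7$, let $p$ be given by \eqref{cubic}, and put
\[
r=p^4+3\ep p^2+\tfrac{22}9\ep^2 ,
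\]
which solves \eqref{ode2}. With $m=3p^2+\ep=1/p'$ we compute
\begin{equation}\label{v}
v:=(pr)'=\frac{5p^4+9\ep p^2+\frac{22}9\ep^2}{3p^2+\ep}
=\frac59\,m+\frac{17}9\,\ep .
\end{equation}
Let $\hat p$, $\hat r$ be the products of $p$, $r$ with a fixed cutoff function equal
to $1$ on $[-1/4,1/4]$ and supported in $(-1/2,1/2)$. Define on $M$
\[
\omega_\ep=\alpha+d\big(\hat p\,e^1+\hat r\,e^2-\hat p\hat r\,e^0\big).
\]
By \eqref{square}, $\omega_\ep^2=\alpha^2$. For $\ep>0$ the form $\omega_\ep$ is
smooth and lies in the class $[\alpha]$. Its $e^{31}$ component at $\rho=0$ is
$1/\ep$.

For $|\rho|\le1/4$ we have $\omega_\ep=\alpha+\omega_{p,r}-v\,e^{30}$. With respect
to $J_7$ this gives
\begin{equation}\label{parts}
\omega_\ep''=(1-v/2)\,\alpha,\qquad \omega_\ep'=\omega_{p,r}-(v/2)\,\nu,\qquad
(\omega_\ep')^2=(v-v^2/4)\,\alpha^2 .
\end{equation}
Since $p'>0$, the form $\omega_\ep'$ is positive wherever $0<v<1$.

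\vspace{0.1cm}

Next we express $v$ as a function of the trace $t=t_\ep(\rho)$ of $\omega_\ep$. We
have
\[
2t=p'+r+7\rho r'=\frac{1+Q}{m},\qquad Q=mr+7p^2(p^2+\ep)(4p^2+6\ep).
\]
Since $p^2=(m-\ep)/3$, the quantity $Q$ is a homogeneous cubic polynomial in
$(m,\ep)$. By the inverse function theorem, the equation $1/(2t)=m/(1+Q)$ is solved
near the origin by $m=A(1/t,\ep)/(2t)$, where $A$ is analytic and $A(0,0)=1$. By
\eqref{v}, for small $|\rho|$ and $\ep$,
\[
v=V_\ep(t_\ep(\rho)),\qquad\mbox{where}\quad
V_\ep(t)=\frac{5A(1/t,\ep)}{18\,t}+\frac{17}9\,\ep .
\]
There is a $t_0$ such that $V_\ep$ satisfies \eqref{slope} for $t\ge t_0$ and all
small $\ep\ge0$. Choose a smooth function $\vartheta\ge t_0$ on $(0,\infty)$ with
$\vartheta(t)=t$ for $t\ge3t_0$ and $0\le d\log\vartheta/d\log t\le1$. After
replacing $V_\ep$ by $V_\ep\circ\vartheta$, we may assume that \eqref{slope} holds
for all $t>0$.

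Choose $\rho_0\le1/4$ and $\ep_0$ so small that $t_\ep(\rho)\ge3t_0$ and
$v=V_\ep(t_\ep(\rho))$ for $|\rho|\le\rho_0$, $0\le\ep\le\ep_0$ and
$(\ep,\rho)\ne(0,0)$. Then $\omega_\ep$ tames $J_7$ at all these points. Extend
$J_7$ from $\{|\rho|\le\rho_0\}$ to a structure $J$ on $M$ which is tamed by
$\omega_0$ outside this set. After decreasing $\ep_0$, every $\omega_\ep$ with
$0<\ep\le\ep_0$ tames $J$ on $M$. Put $\Omega=\omega_{\ep_0}$.

\vspace{0.1cm}

We can now define the constraints. Let $0\le\zeta_2(\rho)\le1$ be a cutoff function
equal to $1$ near $0$ and supported in $(-\rho_0,\rho_0)$. Over $\{|\rho|<\rho_0\}$,
let the fibre of $\cP_\ep$ be $P_V$, with
\[
V(t)=\zeta_2(\rho)\,V_\ep(t)+(1-\zeta_2(\rho))\,V_\ep(t_\ep(\rho)).
\]
This function satisfies \eqref{slope}, which is a convex condition. It depends
smoothly on $(\ep,\rho,1/t)$, up to $\ep=0$ and $1/t=0$. Outside the support of
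$\zeta_2$, let the fibre be
\[
\{\omega:\ \omega'>0,\quad \omega''=\omega_\ep'',\quad \omega^2=\alpha^2\}.
\]
This is a translate of a Calabi-Yau constraint for $J$. By \eqref{parts}, the two
definitions agree on the overlap. Lemma \ref{chords} shows that the $\cP_\ep$,
$0\le\ep\le\ep_0$, form a smooth family of unimodular constraints with negative
chords, asymptotic to $J$. By construction $\omega_\ep\subset\cP_\ep$ for $\ep>0$,
and $\omega_0\subset\cP_0$ away from $\rho=0$.

Finally, suppose that $\omega\subset\cP_0$ is smooth and closed, with
$[\omega]=[\alpha]$. For $\ep=0$ we have $p=\rho^{1/3}$ and $r=|\rho|^{4/3}$, which
are absolutely continuous. So $\omega_0$ is integrable and differs from $\alpha$ by
an exact current. Hence $\int_M\omega\wedge\omega_0=\int_M\alpha^2$. On the other
hand, the negative chords give $\omega\wedge\omega_0\ge\alpha^2$ for $\rho\ne0$, with
equality only where $\omega=\omega_0$. Thus $\omega=\omega_0$ for $\rho\neq 0$. This
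is impossible, since $\omega_0$ is unbounded.
\end{proof}

\subsection{Degenerate volume forms}
On a compact K\"ahler surface, a $C^2$ bound on the density $e^F$ gives a bound on
$\omega$, with no need for a positive lower bound on $e^F$ \cite{Bl}. This too
depends on integrability.

\begin{theorem}\label{degenerate}
There exist a closed almost K\"ahler 4-manifold $(M,J,\Omega)$ and $J$-compatible
symplectic forms $\omega_\ep\in[\Omega]$, $0<\ep\le\ep_0$, such that
$\omega_\ep^2/\Omega^2$ extends to a smooth function on $M\times[0,\ep_0]$, while
\[
\sup_M|\omega_\ep|\ge c/\ep,\qquad \inf_M\varphi_\ep\le c\log\ep+C .
\]
\end{theorem}

\begin{proof}
Take $\kappa=3$ and $W=Y\times[-2,2]$. With $p=p_\ep$ as in \eqref{cubic}, the
function $r=r_\ep=\ep(p^2+\ep)$ solves \eqref{ode2}, and $pr=\ep\rho$. Thus
$\omega_{p,r}$ is compatible with $J_3$ and has square $\ep\alpha^2$ when $\ep>0$. For
$\ep=0$ it is semi-positive away from $\rho=0$.

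We modify these forms near $\partial W$. For any function $f(\rho)$, the pair
$(f',3\rho f'-4f)$ solves \eqref{ode}; denote the corresponding form by $\omega[f]$.
Then $\omega_{p,r}=\omega[f_\ep]$ with $f_\ep=(3\rho p-r)/4$. Let $\chi$ be a smooth
function on $[0,2]$ which vanishes on $[0,1/2]$ and has $\chi'>0$ on $(1/2,2]$. Put
\[
\tilde p=\rho^{1/3}\chi(|\rho|),\qquad
\tilde r=3\int_0^{|\rho|}t^{4/3}\chi'(t)\,dt .
\]
This pair solves \eqref{ode}. The form $\omega_{\tilde p,\tilde r}$ vanishes for
$|\rho|\le1/2$ and is positive for $|\rho|>1/2$. With a cutoff function $\zeta_3$
equal to $1$ on $[-1,1]$ and supported in $(-2,2)$, define
\[
\omega_\ep=\omega\big[\zeta_3f_\ep+(1-\zeta_3)f_0\big]+\omega_{\tilde p,\tilde r}.
\]
For $|\rho|\le1$ this is the sum of a positive form and a semi-positive form. For
$|\rho|\ge1$ it converges to the positive form
$\omega[f_0]+\omega_{\tilde p,\tilde r}$. So $\omega_\ep$ is compatible with $J_3$
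for $0<\ep\le\ep_0$, if $\ep_0$ is small. Put $\Omega=\omega_{\ep_0}$.

Near $\partial W$ we have $\Omega=d\lambda$ with
$\lambda=(\rho^{1/3}+\tilde p)\,e^1+\tilde r\,e^2$. On a level set of $\rho$,
\[
\lambda\wedge d\lambda=2(\rho^{1/3}+\tilde p)\,\tilde r\;e^0\wedge e^1\wedge e^2 ,
\]
and the coefficient has the sign of $\rho$. So $\lambda$ is a positive contact form on
both components of $\partial W$, and Corollary \ref{closing} provides $M$. The square
of $\omega_\ep$ equals $\ep\alpha^2$ for $|\rho|\le1/2$, and $\omega_\ep$ is smooth up
to $\ep=0$ away from $\rho=0$. This proves the smoothness of the volume forms. The
bound on $\sup|\omega_\ep|$ comes from $p'(0)=1/\ep$.

For the potential, we work on $U=\{|\rho|<1/2\}$, where
$\Omega=\omega_{\bar p,\bar r}$ with $\bar p=p_{\ep_0}$ and $\bar r=r_{\ep_0}$. For a
function $f(\rho)$ we have $dd^cf=\omega_{f',3\rho f'}$. Polarizing \eqref{square}
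gives
\[
\ep\,\Delta_{\omega_\ep}f=\big((r+3\rho p)f'\big)',\qquad
\ep\,\Delta_{\omega_\ep}\varphi_\ep=\big(4pr-2\bar pr-2p\bar r\big)' .
\]
So $\Delta_{\omega_\ep}f=\Delta_{\omega_\ep}\varphi_\ep$ on $U$ for an even function
$f$ with
\[
f'=\frac{4pr-2\bar pr-2p\bar r}{r+3\rho p}.
\]
We have $\bar r\ge\ep_0^2$, and $4r\le\ep_0^2$ on $U$ for small $\ep$. Hence
$f'\le-\ep_0^2\,p/(r+3\rho p)\le0$ for $\rho\ge0$. When $\rho\ge2\ep^{3/2}$ we have
$p^2\ge\ep$, so $r=\ep\rho/p\le\rho p$ and $f'\le-\ep_0^2/(4\rho)$. It follows that
$f(\pm1/2)-f(0)\le c\log\ep+C$, and Lemma \ref{barrier} completes the proof.
\end{proof}

\begin{remark}{\rm
Theorem \ref{main} gives no uniform control of the derivatives of $F$ near $\cL$.
In Theorem \ref{degenerate} the function $F$ is not bounded below. The constraints of
Theorem \ref{general} stay within bounded distance of a Calabi-Yau constraint, but
they do not coincide with one outside a compact set. So none of our examples
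contradicts Conjecture \ref{conj1}. Also, the use of Theorem \ref{caps} leaves $b^+$
uncontrolled in Theorems \ref{main} and \ref{degenerate}.}
\end{remark}

\noindent This leaves the following problem.

\begin{question}
Can the volume forms in Theorem \ref{main} be chosen bounded in $C^k$, for some
$k\ge1$ or for all $k$? Can the manifold be chosen with $b^+=1$?
\end{question}

\end{document}
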